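\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}[section]

\begin{document}

\title{Approximating Broadcast Time within $\widetilde O(\sqrt{\log n})$\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the telephone model, a message starts at one vertex of a graph, and in every round each informed vertex may pass it to one neighbor. Minimizing the number of rounds needed to inform all $n$ vertices is NP-hard, and the best published approximation ratio, $O(\log n/\log\log n)$, is two decades old. We give a randomized polynomial-time algorithm with ratio $O(\sqrt{\log n}\,(\log\log n)^{10})$ for arbitrary undirected graphs.
\end{abstract}

\section{Introduction}

A source vertex $s$ of a connected graph $G=(V,E)$ holds a message that all $n$ vertices should learn. In the \emph{telephone model}, time is divided into rounds, and in each round an informed vertex may call one neighbor. A \emph{protocol} lists the calls. The \emph{broadcast time} $b(G,s)$ is the least number of rounds of a protocol that informs every vertex. It is at least $\log_2 n$, and computing it is NP-hard~\cite{SCH}.

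Two lines of work address this hardness. The first restricts the graph. Fomin, Fraigniaud, and Golovach~\cite{FFG} gave fixed-parameter algorithms for the cyclomatic number and the vertex cover number, but the problem later turned out to be NP-hard already for treewidth two~\cite{Tale,AKSS,Egami}. The second keeps the graph arbitrary and approximates. Kortsarz and Peleg~\cite{KP} obtained $2b(G,s)+O(\sqrt n)$ rounds, Ravi~\cite{Ravi} the ratio $O(\log^2n/\log\log n)$, and Bar-Noy et al.~\cite{BGNS} the ratio $O(\log n)$. Elkin and Kortsarz~\cite{EK06} reached $O(\log n/\log b(G,s))$, which is $O(\log n/\log\log n)$. Recent papers still list this as the best known bound~\cite{BFV,KS}. The published lower bound is $3-\varepsilon$~\cite{EK05}.

The logarithmic ratios have a common source. The algorithms repeatedly merge vertices into clusters. Each repetition costs about $b(G,s)$ rounds and divides the number of clusters by at most a power of $b(G,s)$. To do better, most merges must use much shorter paths, and so one must locate the places where an unknown optimal protocol branches.

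\subsection{Our Results}

Our main result essentially halves the exponent of the logarithm.

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm that, given a connected $n$-vertex graph $G$ and a source $s$, finds with high probability a broadcast protocol with $O(\sqrt{\log n}\,(\log\log n)^{10})\cdot b(G,s)$ rounds.
\end{theorem}

Most of the work goes into informing a constant fraction of the vertices.

\begin{theorem}\label{thm:most}
There is a randomized polynomial-time algorithm that finds with high probability a protocol informing at least $3n/4$ vertices in $O(\sqrt{\log n}\,(\log\log n)^{4})\cdot b(G,s)$ rounds.
\end{theorem}

Here is the idea. Order the vertices of an optimal broadcast tree by their number of descendants, and cut this range into at most $\sqrt{\log n}$ windows. On average, a path from the source spends little time in one window, so the many merges needed to cross a window could use short paths. A linear program tells us only with what \emph{mass} each vertex takes part in this branching. Where masses are large, we can afford to inform every vertex. Where they are small, there is spare capacity, and we can afford trees that are very wasteful. The difficulty is the range in between. We cross it in $O(\log\log n)$ bands, using a dichotomy on the ancestors of a relatively heavy vertex. Either an ancestor leads to this vertex with noticeable conditional mass, which limits the waste, or the flow into the vertex is spread so thinly over its ancestors that no degree is exceeded.

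Running Theorem~\ref{thm:most} with changing vertex weights gives $O(\log n)$ protocols such that each vertex is informed by many of them. Executing all of them would lose a factor $\log n$. The last ingredient avoids this loss.

\begin{theorem}\label{thm:combine}
Suppose we are given $f\le4\log n$ protocols from $s$, each with at most $H$ rounds, where $H\ge\log n$, such that every vertex is informed by at least $f/4$ of them. Then a broadcast protocol with $O((\log\log n)^6H)$ rounds can be found in randomized polynomial time.
\end{theorem}

We have not optimized the powers of $\log\log n$.

\subsection{Related Work}

For directed graphs, broadcast has an $O(\log n)$-approximation~\cite{EK05}. Kamali and Seyed-Javadi~\cite{KS} study directed multicast, where only given terminals must be informed, and Hathcock, Kortsarz, and Ravi~\cite{HKR} study informing any $k$ terminals. Better ratios are known for cacti and for bounded pathwidth~\cite{AKSS,Egami}.

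The closest earlier work is~\cite{EK06}. Our merging step is a weighted version of its packing of disjoint trees, and we use flow relaxations in the tradition of~\cite{Ravi,BGNS}. Variables conditioned on an ancestor were used for max-min degree arborescences~\cite{BCG,BR}. We solve our relaxation by the round-or-cut method~\cite{CFLP}, and turn price oracles into fractional covers as in~\cite{CV}. The leaders in the proof of Theorem~\ref{thm:combine} follow the bottleneck technique of Hochbaum and Shmoys~\cite{HS}. We also use heavy paths~\cite{ST} and multiplicative weights~\cite{AHK}.

\section{Preliminaries}

\paragraph{Notation.}
Logarithms are binary, $L=\log n$, and $\lambda=\log L$. We assume that $n$ exceeds a suitable constant. The integer $T$ satisfies $T\ge b(G,s)\ge L$; the algorithm tries all values and keeps the best valid output. We put
\[
\beta=\lceil\log T+\lambda^2\rceil,\qquad K=\lceil T^{1/10}\rceil,\qquad q=\lceil\beta\sqrt L\rceil,\qquad Q=2^q .
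\]
Thus $\beta=O(\lambda\log T)$ and $q/\log K=O(\lambda\sqrt L)$. We write $A\lesssim B$ for $A\le2^{O(\beta)}B$, so powers of $T$ and $2^{O(\lambda^2)}$ are $\lesssim1$. We omit the rounding of exponents. ``Whp'' means with probability $1-n^{-c}$ for any desired constant $c$. For a function $x$ and a set $W$, we write $x(W)=\sum_{w\in W}x_w$.

\paragraph{Protocols.}
The \emph{history tree} of a protocol with $T$ rounds has a node $(v,j)$ whenever $v$ is informed after round $j\le T$. The children of $(v,j)$, for $j<T$, are $(v,j+1)$ and, if $w$ gets the message from $v$ in round $j+1$, also $(w,j+1)$. The tree is binary and has one leaf for each informed vertex. Its downward paths project to paths of $G$.

Packets on edge-simple paths with edge congestion $c$ and length at most $d$ can be scheduled in $O(c+d)$ steps, with one packet per edge and step, in randomized polynomial time~\cite{LMR94,LMR99}. Replace each vertex by an edge, and let the vertex make a call when a packet crosses that edge. This gives the following.

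\begin{lemma}\label{lem:route}
Suppose that some paths start at informed vertices and have at most $w$ edges, and that every vertex lies on at most $w$ of them. Then all their vertices can be informed in $O(w)$ rounds by calls along the paths.
\end{lemma}

\paragraph{Plans.}
A \emph{plan} consists of disjoint vertex sets, called \emph{clusters}, whose elements are its \emph{members}. Each cluster has a \emph{home} vertex and a collection of paths, and each path belongs to one of the \emph{phases} $1,2,\dots$. A path starts at the home or on a designated path of the same cluster from an earlier phase. A member is the home or lies on a designated path. Following the designations back to the home gives the \emph{route} of the member, a sequence of paths. Every phase has a \emph{width} $w$: its paths have at most $w$ edges, and every vertex lies on at most $w$ of them. The \emph{cost} of the plan is the sum of the widths.

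By Lemma~\ref{lem:route}, if the homes of some clusters are informed, then their members can be informed along their routes in $O(\text{cost})$ rounds. We use three operations.
\begin{itemize}
\item Members can be deleted, together with the paths that are no longer on a route.
\item Each cluster can be \emph{rehomed} at one of its members by first traversing that member's route backwards. This doubles the cost.
\item A plan whose members are the homes of given clusters \emph{merges} these clusters. It is run first, and the costs add up. Clusters with the same home merge for free.
\end{itemize}

\paragraph{Linear programming.}
A fractional assignment of items to bins can be rounded within its support, in polynomial time, so that the load of each bin grows by at most the size of the largest item it receives~\cite{LST}. We also need a consequence of duality. In it, each plan covers some \emph{labels} and uses some amount of each \emph{resource}.

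\begin{lemma}\label{lem:cover}
Let $R$ be a set of at most $n$ labels, and let the resources have capacities $c_r$. Suppose that for every nonempty $R'\subseteq R$ and all prices $\pi_r\ge0$ we can find in polynomial time a plan that covers some number $m\ge1$ of labels of $R'$ and has price at most $m\sum_r\pi_rc_r/|R'|$. Then we can find nonnegative multipliers on polynomially many such plans that cover every label at least once and put load at most $(1+\ln n)c_r$ on each resource $r$.
\end{lemma}

\begin{proof}
Let $\alpha\ge0$ be label weights with $\alpha(R)>(1+\ln n)\sum_r\pi_rc_r$. Some set $R'$ of heaviest labels satisfies $|R'|\min_{R'}\alpha\ge\alpha(R)/(1+\ln n)$. The plan returned for $R'$ covers more weight than its price. So the dual system, which asks for such $\alpha,\pi$ with no plan covering more weight than its price, is infeasible and has a separation oracle. The ellipsoid method~\cite{GLS} finds an infeasible subsystem of polynomial size, and Farkas' lemma gives the multipliers.
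\end{proof}

\section{Merging Clusters along Flows}

Let $\sqrt T\le\ell=O(T)$, so that $K^2\le\ell$. A \emph{network} of span $\ell$ gives each vertex a \emph{mass} $x_v\in[0,1]$ and a \emph{root mass} $\rho_v\ge0$. It gives each arc (directed edge) a mass $x_e\ge0$, and the arcs leaving $v$ have total mass at most $\ell x_v$. A vertex $w$ is \emph{fed} if it comes with a distribution on directed paths of at most $\ell$ arcs ending at $w$ such that
\[
x_w\Pr[\text{the path uses }e]\le x_e,\qquad x_w\Pr[\text{the path starts at }v]\le\rho_v
\]
for all $e$ and $v$. The network is \emph{complete} if all vertices of positive mass are fed. A rooted forest whose depth and out-degrees are at most $\ell$ gives a complete network. Complete networks form a linear program of polynomial size, with one layered flow for each $w$.

\paragraph{The merging step.}
The input is a set $W$ of fed vertices of positive mass and a set $F$ of \emph{forbidden} vertices. Every vertex heavier than some vertex of $W$ must be fed.
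\begin{enumerate}
\item Block the vertices of $F$. The \emph{region} of an unblocked $w\in W$ consists of the vertices that lie on one of its feeding paths after the last blocked vertex of that path. While the region of some $w$ meets $K$ other regions, join $w$ to the $K$ corresponding vertices of $W$, each by a path of at most $2\ell$ edges within the two regions. The union of these $K$ paths is a \emph{nucleus}. Block its vertices.
\item Scan the unblocked vertices of $W$ by decreasing mass. A vertex whose region misses the regions of all earlier leaders becomes a \emph{leader}. Any other vertex becomes a \emph{follower} of a leader whose region it meets, and is joined to it by a path of at most $2\ell$ edges within the two regions.
\item The \emph{trace} of a leader $w$ follows a random feeding path backwards until it meets a blocked vertex or reaches the start. The leaders' regions are disjoint, so for each blocked $v$,
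\begin{equation}\label{eq:trace}
\sum_wx_w\Pr[\text{trace stops at }v]\le\ell x_v,\qquad
\sum_wx_w\Pr[\text{trace is never blocked}]\le\rho(V).
\end{equation}
A leader is \emph{tied} if its trace stops on a nucleus with probability at least $1/2$. Using~\cite{LST}, choose one such trace for each tied leader, its \emph{tie}. The leaders tied at a vertex $v$ then have total mass at most $2\ell x_v$ plus the largest of their masses.
\end{enumerate}
A \emph{full group} consists of the vertices of $W$ on a nucleus, the leaders tied to it, and their followers. Its home is a heaviest vertex among the nucleus and these leaders, taken from $W$ if possible. A \emph{loose group} is an untied leader with its followers, or a single vertex of $W\cap F$. Its home is the leader or that vertex.

\begin{lemma}\label{lem:step}
The groups partition $W$, and the following hold.
\begin{itemize}
\item[(a)] The homes are distinct, fed, and at least as heavy as the members of their groups. Each full group has more than $K$ members.
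\item[(b)] The groups are the clusters of a plan with five phases and $O(|W|)$ paths. The paths avoid $F$ and have at most $2\ell$ edges. In each phase a vertex lies on at most $K^2$ paths, not counting ties that start at it.
\item[(c)] The homes of the loose groups have total mass at most $2\rho(V)+2(\ell+1)x(F)$.
\item[(d)] If $W'$ is the set of homes of the full groups, then $x(W)\le T^3\bigl(x(W')+\rho(V)+x(F)\bigr)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds by construction. For (b), the phases lead from the home to the nucleus, then to its center, along its $K$ paths, along the ties, and to the followers. The nuclei are disjoint, and so are the leaders' regions. After Step~1 each region meets fewer than $K$ others, so a vertex lies in at most $K$ regions and a region is used by at most $K$ follower paths.

Part (c) follows from~\eqref{eq:trace}. For (d), a nucleus has $O(K\ell)$ vertices, none heavier than its home. The tied leaders weigh at most $2\ell$ times the total mass of the nuclei, the untied leaders are bounded by (c), and each leader has fewer than $K$ followers, none heavier than itself.
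\end{proof}

The next lemma repeats the step and discards members to keep the degrees small.

\begin{lemma}\label{lem:harvest}
Let $W$ be as above, with all its masses at least $a$. Let $\pi\ge0$ be vertex prices, and let $1\le j\lesssim1$. In polynomial time we can find a plan with $O(j)$ phases of width $O(\ell)$ that has at least $x(W)$ members, all from $W$, and at most $|W|(2/K)^j+4\rho(V)/a$ clusters. The vertices on its paths have total price $\lesssim\sum_vx_v\pi_v/a$.
\end{lemma}

\begin{proof}
Put $\Pi=\sum_vx_v\pi_v$. Start with singleton clusters and apply $j$ merging steps to their homes. When there are $m$ clusters, forbid the vertices of price above $4K(\ell+1)\Pi/(am)$. They have mass at most $am/(4K(\ell+1))$. By Lemma~\ref{lem:step}, the step leaves at most $2m/K+2\rho(V)/a$ clusters and has price $O(K\ell^2\Pi/a)$.

It remains to thin the ties. The \emph{bundle} of a leader is the union of its cluster and those of its followers. In a full group with home $h$, the leaders $w$ tied at one vertex satisfy $\sum x_w/x_h\le2\ell+1$. Keep the $2\ell+1$ largest of their bundles. These contain at least $\sum(x_w/x_h)\,|\text{bundle of }w|$ members. Hence the sum over all clusters of the mass of the home times the number of members never decreases. It starts at $x(W)$, and masses are at most $1$.
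\end{proof}

Since an optimal protocol reaches every vertex, there is a complete network of span $T$ with all masses $1$ and with root mass $1$, placed at $s$. This lets us merge arbitrary clusters along long paths.

\begin{lemma}\label{lem:long}
Let $Y\ge2$ and $j=\lceil\log Y/\log K\rceil$.
\begin{itemize}
\item[(a)] At extra cost $O(jT)$, any clusters can be merged so that every new cluster contains at least $Y$ old ones, apart from at most $2j$ exceptional clusters.
\item[(b)] Suppose also that each old cluster comes with a random path of $O(T)$ edges starting at its home, and that every vertex lies on at most $Y$ of these paths in expectation. Then whp, at extra cost $O(jT)$, the home of each non-exceptional new cluster can be moved to the end of the path of one of its old clusters.
\end{itemize}
\end{lemma}

\begin{proof}
Apply $j$ merging steps in this network with $F=\emptyset$. In each step at most $2T+1$ ties start at a vertex, and there are at most two loose groups, which we set aside. This proves (a). For (b), choose independently in each new cluster a uniformly random old cluster and a random path for it. Every vertex lies on at most one chosen path in expectation, hence on $O(\log n)=O(T)$ of them whp. Rehome the merging plan at the chosen old home and prefix the reversed path.
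\end{proof}

\section{Clustering through Short Cores}\label{sec:window}

Let $R$ be a set of $N\ge Q$ vertices, called \emph{labels}, and let $\sqrt T\le\ell=O(T)$. An \emph{$\ell$-witness} for $R^*\subseteq R$ consists of cores and legs:
\begin{itemize}
\item The \emph{cores} are at most $T^2N/Q$ vertex-disjoint rooted trees in $G$, with depth and out-degrees at most $\ell$.
\item Each $t\in R^*$ has a \emph{leg}, a path of at most $T$ edges from a core vertex to $t$. At most $Q$ legs start in any one core, and every vertex lies on at most $T^3$ legs.
\end{itemize}

\begin{lemma}\label{lem:window}
Given $R$ and $\ell$, we can find whp in polynomial time a plan of cost $O(\lambda^2\beta T+\lambda^3\sqrt L\,\ell)$ that has $\lesssim N/Q$ clusters and whose members are labels. It has at least $|R^*|-N/L^2$ members for every $R^*$ that has an $\ell$-witness.
\end{lemma}

The proof takes the rest of this section. Fix a large constant $C_1$ and put $\Lambda=2^{C_1\beta}$. Then fix a much larger constant $C_0$ and put $Z=C_0\beta$. Until the last paragraph, constants hidden in $\lesssim$ may depend on $C_1$ but not on $C_0$. So a quantity that is $\lesssim2^{-Z/500}$ is at most $\Lambda^{-3}$. Since $Q\le n$, we have $2^Z=n^{o(1)}$, and also $Z=o(q)$.

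\subsection{The linear program}

Fix a witness with $|R^*|$ largest. The \emph{size} of a core vertex is the number of legs that start in its subtree. Delete the vertices of size $0$, and let the \emph{level} of each other core vertex be $\lceil\log\text{size}\rceil$. The \emph{core path} of a label runs from the root to the start of its leg.

The sizes sum to at most $(\ell+1)N$. Hence, for a suitable $S\lesssim1$, there are at most $N/\Lambda$ labels of each of the following kinds: those in a core of size below $Q/S$; those whose leg starts at a vertex of size above $S$; and those whose core path passes from a vertex to a child more than $S$ times smaller. Remove these labels from $R^*$ without changing the levels. With $\gamma=\log S+1$, every core path now begins at level at least $q-\gamma$, ends at level at most $\gamma$, and drops by at most $\gamma$ per arc.

\paragraph{Base variables.}
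A \emph{node} is a pair (vertex, level), and a \emph{link} is an arc between nodes whose vertices are adjacent. The variables $x_a$ and $x_e$ indicate that node $a$ or link $e$ occurs in the witness. The variable $x_{e,a}$ indicates that $e$ lies on the path from a root to $a$. We also take a complete network $x^*$ of span $\ell$ with root mass at most $T^2N/Q$. We require $x_a\le x^*_v$ when $a$ is a node at $v$, and $x_{e,a}=x_e$ when $e$ enters $a$. We also require
\begin{equation}\label{eq:base}
\sum_{e\text{ leaves }a}x_e\le\ell x_a,\quad
\sum_{e\text{ enters }a}x_e\le x_a,\quad
\sum_ex_{e,a}\le\ell x_a,\quad
\sum_{a\text{ of level }\sigma}x_a\le\frac{2(\ell+1)N}{2^\sigma}.
\end{equation}

\paragraph{Types.}
The remaining constraints depend on thresholds applied to a given base point. Let $z_i=0.95^iq$ for $i=0,\dots,k$, where $k=O(\lambda)$ is the last index with $z_k\ge Z$. A node $a$ is \emph{$i$-heavy} if $x_a\ge2^{-z_i}$, and \emph{$i$-light} otherwise. A link $e$ is \emph{$i$-tight for $a$} if $x_{e,a}\ge2^{-z_i/10}x_e$.

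On a core path, let $A_i$ be the last $i$-heavy node and let $\sigma_i$ be its level; put $\sigma_i=q$ if there is no such node. All nodes after $A_i$, in particular those of level below $\sigma_i$, are $i$-light. Consider the links of the path from $A_{i+1}$ (or from the root, if $A_{i+1}$ does not exist) to $A_i$. If there are any, the last one is $i$-tight for $A_i$, and we let $\tau_i$ be the level of the head of the first one that is $i$-tight for $A_i$. Otherwise put $\tau_i=\sigma_i$. The \emph{type} of a label is the list of all $\sigma_i$ and $\tau_i$. There are $2^{O(\lambda^2)}$ types.

\paragraph{The schedule of a type.}
We will cluster the labels of each type by a sequence of \emph{reductions}. Each reduction passes from a random sample of density $2^{-J}$ to a sparser one. Initially $J=Z$. For $i=0,\dots,k-1$, abbreviate
\[
z=z_i,\quad z'=z_{i+1},\quad\sigma=\sigma_i,\quad\sigma'=\sigma_{i+1},\quad\tau=\tau_i,
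\]
and do the following, moving to the next $i$ as soon as $J\ge\sigma'-z'$.
\begin{enumerate}
\item Apply \emph{growth reductions} until $J\ge\max\{\sigma,z\}$. Each raises $J$ by $\delta=\min\{J,z'\}/400$.
\item If $J<\tau-z$, apply a \emph{tight reduction}, which raises $J$ to $\tau-z$.
\item Apply growth reductions until $J\ge\tau$.
\item If $J<\sigma'-2z$, apply a \emph{diffuse reduction}, which raises $J$ to $\sigma'-2z$.
\item Apply growth reductions.
\end{enumerate}
Iteration $i$ begins with $J\ge\sigma_i-z_i$, so it has $O(\lambda)$ reductions. There are $O(\lambda^2)$ in total, and at the end $J\ge\sigma_k-z_k$.

\paragraph{Chains.}
A variable $y_{t,\theta}$ indicates that $t\in R^*$ has type $\theta$. We require $\sum_\theta y_{t,\theta}\le1$ and $\sum_{t,\theta}y_{t,\theta}\ge N^*$, where $N^*$ is a guess for $|R^*|$.

For each type $\theta$ and each of its reductions, the program has a separate system of measures $\mu_t$ of total mass $y_{t,\theta}$ on \emph{chains}. A chain consists of at most $\ell$ links, each lowering the level by an amount in $[0,\gamma]$, followed by a leg of at most $T$ edges to $t$. All its nodes must be $(i+1)$-light. In the witness, $\mu_t$ is concentrated on a suffix of the core path of $t$ followed by its leg.

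A \emph{site} is a node or a separate copy of a vertex for use by legs. A node $a$ of level $j$ has $\mathrm{size}(a)=2^j$. A leg copy $a$ has $\mathrm{size}(a)=T^3$ and $x_a=1$. An event is \emph{$(\alpha,m)$-bounded} if $\mu_t$ gives it measure at most $\alpha$ for each $t$, and $\sum_t\mu_t$ gives it measure at most $m\alpha$. Let $\bar x_v$ be the sum of $x_a$ over the $(i+1)$-light nodes at $v$. In every system, ``visits $a$'' must be $(x_a,\mathrm{size}(a))$-bounded. The other requirements are as follows.
\begin{itemize}
\item \emph{Growth.} A chain starts at a node $u$ with level in $(J+6\delta-\gamma,\,J+6\delta]$. The event ``starts at $u$ and visits $a$'' is $(x_u,\mathrm{size}(a))$-bounded. There is a complete network $x'$ of span $\ell$ with $x'_v\le\bar x_v$ and root mass $\lesssim N2^{-J-110\delta}$. For each node $a$ at $v$ of level above $J$, ``visits $a$'' is $(x'_v,\mathrm{size}(a))$-bounded. In the witness, $x'$ consists of the parts of the core paths of type $\theta$ with levels in $(J,J+110\delta]$.
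\item \emph{Tight.} A chain is tagged by a link $e$ and starts at the head of $e$, which has level $\tau$. It has a marked node $B$ of level $\sigma$ for which $e$ is $i$-tight. The event ``has tag $e$ and visits $a$'' is $(x_e,\mathrm{size}(a))$-bounded. For each $e$ there is a complete network $x^e$ of span $\ell$ with root mass $1$, represented by the variables $x_ex^e$, and $\sum_ex_ex^e_v\le\ell\bar x_v$. The event ``has tag $e$ and mark $B$'' is $(x_ex^e_B,2^\sigma)$-bounded. In the witness, $B=A_i$, the tag is the first tight link, and $x^e$ is the union of the paths from the head of $e$ to the marks of the chains tagged $e$.
\item \emph{Diffuse.} A chain starts at a level in $(\sigma^*-\gamma,\sigma^*]$, where $\sigma^*=\sigma'-z/2$. It has a marked $i$-heavy node $B$ of level $\sigma$, and none of its links with head above level $\tau$ is $i$-tight for $B$. The event ``uses $e$ before its mark, and the mark is $B$'' is $(x_{e,B},2^\sigma)$-bounded. In the witness, $B=A_i$.
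\end{itemize}
If $\sigma_k<q$, the type also has an \emph{exit system}. Its chains start at a $k$-heavy node of level $\sigma_k$, with no lightness requirement.

Reductions occur only when $J<\sigma'-z'$. Together with $\gamma\ll Z$, this shows that the witness satisfies all these constraints, whichever base point defined the thresholds. Each system is a flow in a layered graph that remembers the label, the start or tag, and the mark. So the program has polynomial size. Its flows decompose into polynomially many walks. We impose the bounds on expected numbers of visits, and remove cycles when walks are put into plans.

\paragraph{Solving the program.}
We run the ellipsoid method on the base variables. Given a point satisfying the base constraints, build the program for its thresholds and test whether the point extends to a solution. If it does not, Farkas' lemma gives a violated inequality that the witness satisfies, with bit size bounded independently of the point. Hence for $N^*\le|R^*|$ we find a point that extends to a solution for its own thresholds. Take the largest $N^*$ for which this succeeds. In the resulting solution, $\bar x_v\lesssim2^{-z'}$.

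At least $N^*-N/\Lambda$ labels have $\sum_\theta y_{t,\theta}\ge1/\Lambda$. Assign each of them a type with $y_{t,\theta}\gtrsim1$, and ignore the other labels.

\subsection{The three reductions}

Fix a type and a reduction from $J$ to $J'$. Let $R_J$ contain each label of this type independently with probability $2^{-J}$.

\begin{claim}\label{cl:reduction}
Given $R_J$, we can compute a random plan with members in $R_J$ that has $O(\lambda\sqrt L)$ phases of width $O(\ell)$ followed by three phases of width $O(T)$. Over the choice of $R_J$ and the plan:
\begin{itemize}
\item[(i)] the expected number of labels of $R_J$ that are not members is $O(N2^{-J}/\Lambda)$;
\item[(ii)] the expected number of clusters is at most $N2^{-J'}/\Lambda^2$;
\item[(iii)] each vertex lies on a path of the plan with probability at most $\Lambda^{-2}$.
\end{itemize}
\end{claim}

\begin{proof}
Write $\mu=\sum_t\mu_t$ for the total measure of the system. In a tight reduction, call $(e,B)$ \emph{poor} if the chains with tag $e$ and mark $B$ have $\mu$-measure below $2^\sigma x_{e,B}/\Lambda'$. In a diffuse reduction, call $B$ poor if the chains with mark $B$ have $\mu$-measure below $2^\sigma x_B/\Lambda'$. By~\eqref{eq:base}, the poor chains have total measure $O(\ell^2N/\Lambda')$. For a suitable $\Lambda'\lesssim1$, all but $N/\Lambda$ labels of the type therefore have at least half of their measure on chains that are not poor. Give up the other labels, and condition each remaining $\mu_t$ on those chains. In a growth reduction, just normalize $\mu_t$.

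Let $\nu$ be the sum of the resulting probability measures over $R_J$. By Chernoff's bound, whp $|R_J|\lesssim N2^{-J}$ and
\begin{equation}\label{eq:sample}
\nu(E)\lesssim\alpha(1+m2^{-J})\quad\text{for each $(\alpha,m)$-bounded event $E$ listed above.}
\end{equation}
If this fails, we return the empty plan.

\medskip\noindent\textbf{Rounding for growth and tight reductions.}
Let $\varepsilon=2^{-J/2}$. A chain of $t$ is \emph{crowded} if its leg contains a vertex to which the legs of the other sampled labels give measure above $\varepsilon$. Each leg copy has expected $\nu$-measure $\lesssim2^{-J}$. So, by independence and Markov's inequality, the expected crowded measure of a sampled label is $\lesssim\varepsilon$. Give up the labels whose crowded measure exceeds $1/2$, and condition the others on uncrowded chains. Now each leg copy either has measure $O(\varepsilon)$ or is \emph{private}, meaning that one label gives it measure above $\varepsilon$ and no other label uses it. A given copy is private with probability $\lesssim\varepsilon$.

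We use three kinds of resources: a vertex on a path other than a leg, with price $\pi_v$; a non-private vertex on a leg, with price $\pi'_v$; and the number of clusters, with price $\kappa$. Legs form the last phase of a plan. Below we give oracles for Lemma~\ref{lem:cover} with capacities $\lesssim2^{-Z/4}$ on the vertex resources and $\lesssim N2^{-J'-Z/400}$ on the number of clusters.

Given the multipliers, select each plan independently with probability equal to $\ln\Lambda$ times its multiplier, capped at $1$. Assign each label to the first selected plan that covers it. A label stays unassigned with probability at most $1/\Lambda$. Delete an assigned label if its route shares a vertex resource with another selected plan. A route has $\lesssim1$ vertices, so this has probability at most $1/\Lambda$. In each phase, the remaining paths of different plans are disjoint, so their union is a plan. It satisfies (i)--(iii).

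\medskip\noindent\textbf{The oracle for a growth reduction.}
Let $R'$ be a set of remaining labels, and restrict $\nu$ to them. If $|R'|\le N2^{-J-2\delta}$, return one label with no paths. Assume otherwise. By~\eqref{eq:sample}, the average price of a chain is
\[
\lesssim\bigl(2^{6\delta-z'}\pi(V)+\varepsilon\pi'(V)\bigr)/|R'|.
\]
Discard the chains of more than twice the average price.

The \emph{near part} of a chain consists of its nodes of level above $J$, and the rest is its \emph{far part}. Let $f(v)$ be the measure of the remaining chains whose near part visits $v$. The \emph{peak} of a chain is a fixed vertex of its near part that maximizes $f$. Chains with $f(\text{peak})\le n^{-3}$ have negligible measure. So for some $\varphi$, the chains with $\varphi\le f(\text{peak})<2\varphi$ have measure $\gtrsim|R'|$; keep only these. Next discard the chains starting at nodes $u$ where the kept measure is below $2^{3\delta}x_u$. By~\eqref{eq:base} they weigh $\lesssim N2^{-J-3\delta}$, which is negligible. Let $P$ be the measure that is left.

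At most $(\ell+1)|R'|/\varphi$ vertices have $f\ge\varphi$. Hence half of $P$ is carried by chains whose peaks lie in a set $W$, where each $B\in W$ is the peak of chains of $P$-measure $\gtrsim\varphi$. Since $f(v)\lesssim2^{6\delta}x'_v$, we have $x'(W)\gtrsim2^{-6\delta}|R'|$.

We first grow a cluster of peaks. Put $\Pi=\sum_vx'_v\pi_v$, and forbid the vertices of price above $2^{100\delta}\Pi/x'(W)$. Their mass is at most $2^{-100\delta}x'(W)$, and the root mass of $x'$ is $\lesssim2^{-102\delta}x'(W)$. Apply $j=\lceil3\delta/\log K\rceil$ merging steps in $x'$. After each step keep only the full groups, and in each group only the $K+1$ vertices that defined its nucleus. Since $T^{3j}\le2^{90\delta}T^3$, Lemma~\ref{lem:step}(d) shows that some cluster survives. It contains a set $W_0$ of $(K+1)^j$ peaks, so $2^{3\delta}\le|W_0|\lesssim2^{3\delta}$. Its paths contain $\lesssim2^{3\delta}$ vertices, none forbidden.

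We now connect these peaks to labels. For $B\in W_0$, draw a chain from $P$ with peak $B$ and walk back to its start $u$. Then draw a fresh chain from $P$ starting at $u$ and follow it to its label. We claim that every vertex $v$ lies on $\lesssim1$ of these walks in expectation.
\begin{itemize}
\item If $v$ is on the near part of a chain in $P$, then $f(v)<2\varphi$. Each peak has measure $\gtrsim\varphi$, so the backward walks and the fresh near parts visit $v$ in expectation $\lesssim f(v)/\varphi$ times.
\item By~\eqref{eq:sample}, the chains starting at $u$ whose far part visits $v$ have measure $\lesssim x_u$. The total $P$-measure at $u$ is at least $2^{3\delta}x_u$. So each fresh far part visits $v$ with probability $\lesssim2^{-3\delta}$.
\end{itemize}
A walk has $O(T)$ vertices. A maximal vertex-disjoint family of possible walks therefore has $\gtrsim2^{3\delta}$ members, and they end at distinct labels. Append them to the cluster. The price per covered label is
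\[
\lesssim\bigl(2^{106\delta-z'}\pi(V)+\varepsilon\pi'(V)+N2^{-J-2\delta}\kappa\bigr)/|R'|.
\]
As $Z/400\le\delta\le z'/400$ and $J'=J+\delta$, this gives the required capacities.

\medskip\noindent\textbf{The oracle for a tight reduction.}
Here $J\ge\max\{\sigma,z\}$. Put $h=z/10$ and restrict $\nu$ to $R'$. The \emph{tail} of a chain runs from its mark to its label. Let $\nu(e)$ be the measure of the chains with tag $e$, and let
\[
c(e)=x_e\kappa+x_e\sum_vx^e_v\pi_v+\int_{\text{tag }e}(\text{price of the tail})\,d\nu .
\]
By~\eqref{eq:base} and~\eqref{eq:sample}, $\sum_ec(e)\lesssim N2^{-\tau}\kappa+2^{-z'}\pi(V)+\varepsilon\pi'(V)$. Choose $e$ minimizing $c(e)/\nu(e)$. This ratio is at most $\sum_ec(e)/|R'|$.

Half of the measure with tag $e$ has tails of price at most $2c(e)/\nu(e)$. Every vertex lies on tails with tag $e$ of measure $\lesssim x_e$. So we can greedily choose $m\gtrsim\nu(e)/x_e$ vertex-disjoint cheap tails, and we may take $m\lesssim Q$. Each of their marks $B$ is not poor, and $e$ is tight for it. Hence $x^e_B\gtrsim x_{e,B}/x_e\ge2^{-h}$.

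Apply Lemma~\ref{lem:harvest} to these marks in $x^e$, with $j=O(q/\log K)$. We obtain $\lesssim2^h$ clusters that contain $\gtrsim2^{-h}m$ marks and have price $\lesssim2^h\sum_vx^e_v\pi_v$. Append the tails. The price per covered label is $\lesssim2^{2h}c(e)/\nu(e)$. So the capacities are $\lesssim2^{2h-z'}$, $2^{2h}\varepsilon$, and $N2^{2h-\tau}$. Since $2h=z/5$, $J\ge z$, and $J'=\tau-z$, they are as required.

\medskip\noindent\textbf{A diffuse reduction.}
Here $\tau\le J<\sigma'-z'$. Each remaining sampled label draws a chain and attaches to its mark along the tail. Every vertex lies on $\lesssim2^{-z'}+2^{-J}$ of these tails in expectation, hence on $O(T)$ of them whp. It remains to cluster the chosen marks.

Let $\omega_B$ be the distribution of the part of a chain before its mark, under $\mu$ conditioned on the mark $B$. A chosen $B$ is $i$-heavy and not poor. So each link $e$ with head above level $\tau$ satisfies
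\begin{equation}\label{eq:diffuse}
\omega_B(e)\lesssim x_{e,B}/x_B\le2^{0.9z}x_e
\end{equation}
whenever $\omega_B(e)>0$. The first link of every chain is of this kind, because $\sigma^*-2\gamma>\tau$.

For the other links we bound the total load. Let $d_v$ be the sum, over the sampled labels with marks $B$, of the $\omega_B$-probability of visiting $v$ at level at most $\tau+\gamma$. Then $\mathbb E[d_v]\lesssim2^{\tau-J}\bar x_v\lesssim2^{-z'}$. Give up a label if, with probability above $1/2$, its $\omega_B$-path visits at such a level a vertex with $d_v>2$. By independence and Markov's inequality, this happens with probability $\lesssim2^{-z'}$. Condition the other paths on avoiding such visits.

We define a network $\hat x$ of span $\ell+4$, using a suitable factor $\Lambda''\lesssim1$. An arc gets $\Lambda''2^{0.9z}$ times the mass of its links that leave $(i+1)$-light nodes. To this we add the sum, over the labels, of the probability that the conditioned path uses the arc with head at level at most $\tau$. A vertex gets
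\[
\hat x_v=\min\{1,\ \Lambda''2^{0.9z}\bar x_v+2d_v\}.
\]
Its root mass is $\Lambda''2^{0.9z}$ times the mass of the links leaving its nodes with level in $(\sigma^*-\gamma,\sigma^*]$.

We have $\Lambda''2^{0.9z}\bar x_v\lesssim2^{-z/20}$, and the added terms on the arcs leaving $v$ sum to at most $\min\{4,2d_v\}$. So this is a network. The remaining marks have mass $1$, and by~\eqref{eq:diffuse} they are fed. The total root mass is $\lesssim N2^{0.9z-\sigma^*}=N2^{-J'-0.6z}$.

For any prices, Lemma~\ref{lem:harvest} with $a=1$ and $j=O(q/\log K)$ gives a plan containing all these marks. It has $\lesssim N2^{-J'-0.6z}$ clusters and price $\lesssim\sum_v\hat x_v\pi_v$. Lemma~\ref{lem:cover}, with a single label covered by each such plan, gives a distribution on these plans that uses $v$ with probability $\lesssim\hat x_v$. Draw one and append the tails. Since $\mathbb E[\hat x_v]\lesssim2^{-z/20}$, properties (i)--(iii) hold.
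\end{proof}

\subsection{Proof of Lemma~\ref{lem:window}}

\paragraph{Composing the reductions.}
Fix a type, and take nested samples for its exponents $Z=J_0<J_1<\dots$. Apply Claim~\ref{cl:reduction} to each sample before drawing the next. In the plan for $R_{J_r}$, drop the clusters with fewer than $\Lambda2^{J_{r+1}-J_r}$ members. By (ii), they hold at most $N2^{-J_r}/\Lambda$ labels in expectation. Whp, every other cluster has at least half its expected number of members in the next sample.

Now compose the plans, starting with singleton clusters on the last sample. Rehome each cluster at a member that is covered by the composition of the later plans, and drop the cluster if there is no such member. Let $u_r$ be the expected number of uncovered labels of $R_{J_r}$. Then
\[
u_r2^{J_r}\le O(N/\Lambda)+2u_{r+1}2^{J_{r+1}},
\]
so $u_0\le2^{O(\lambda^2)}N2^{-Z}/\Lambda$. The composed plan has cost $O(\lambda^2(T+\lambda\sqrt L\,\ell))$, and its homes belong to the last sample.

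The plans of different types are independent. Delete a member if its route meets the plan of another type. By (iii), this has probability at most $1/\Lambda$. After padding to a common sequence of widths, the remaining plans form a single plan.

To reach the first samples, apply Lemma~\ref{lem:long}(a) beforehand to all typed labels, with $Y=\Lambda2^Z$, and compose in the same way. The exceptional clusters are declared \emph{finished}. The expected number of typed labels lost is $2^{O(\lambda^2)}N/\Lambda$, which is at most $N/L^3$ for large $C_1$.

Clusters of types with $\sigma_k=q$ are also finished. Whp there are at most $2^{O(Z)}N/Q$ of them. Every other home has a random chain in its exit system. By the analogue of~\eqref{eq:sample}, whp these chains visit each vertex at most $2^{O(Z)}$ times in expectation. Apply Lemma~\ref{lem:long}(b) and declare its exceptional clusters finished. Now every unfinished cluster has a home $v$ with $x^*_v\ge2^{-z_k}$.

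\paragraph{Crossing the heavy vertices.}
An unfinished cluster has \emph{rank} $r$ if its home has $x^*$-mass in $(2^{-r-1},2^{-r}]$. The ranks are at most $Z'=\lceil z_k\rceil=O(Z)$. Put $p=\lceil q/(Z'\log K)\rceil$.

An \emph{epoch} consists of $p$ merging steps in $x^*$, performed for all ranks in parallel. For rank $r$, the vertices of mass above $2^{-r}$ are forbidden. At most $4\ell2^rx^*_v+2$ ties of rank $r$ start at $v$, and none if $x^*_v>2^{-r}$. Summing over the ranks, each phase has width $O(\ell+Z'K^2)=O(\ell)$, and no member is discarded. The groups are treated as follows.
\begin{itemize}
\item A full group keeps its rank and enters the next step.
\item A loose group whose trace is never blocked with probability at least $1/4$ is finished. By~\eqref{eq:trace}, there are at most $2^{Z'+3}T^2N/Q$ such groups per step and rank.
\item For any other loose group, the trace stops at a forbidden vertex with probability at least $1/4$. We set the group aside, with its trace conditioned on this event.
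\end{itemize}
By~\eqref{eq:trace}, the traces set aside in one epoch visit each vertex at most $2^{O(Z)}$ times in expectation. At the end of the epoch we apply Lemma~\ref{lem:long}(b) to these groups, at cost $O(\lambda T)$. Exceptional clusters are finished. Every other new cluster has smaller rank than one of the groups it contains.

Let $\Phi$ be the sum of $K^{p\cdot\text{rank}}$ over the unfinished clusters. Of the clusters of a given rank, at most a $K^{-p}$ fraction remains after all $p$ steps, and no more groups are set aside than there were clusters. So an epoch multiplies $\Phi$ by at most $2K^{-p}\le K^{-p/2}$. Initially $\Phi\le NK^{pZ'}$, and $Q\le K^{pZ'}$. After $4Z'$ epochs, at most $N/Q$ unfinished clusters remain. The epochs cost $O((\lambda\sqrt L+\beta)\ell+\lambda\beta T)$ in total.

The final plan has the stated cost and at most $2^{O(Z)}N/Q$ clusters. With probability at least $1/2$, it has at least $N^*-N/(2L^2)$ members. We can check this and repeat. Only $3N/\Lambda$ labels were removed from the witness, so the lemma follows. \qed

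\section{Informing Most Vertices}

\subsection*{Proof of Theorem~\ref{thm:most}}

Let $g=q-C\beta$ for a large constant $C$, so that $g\ge0.9q$. Put $S_0=V$, and obtain $S_{i+1}$ from $S_i$ by keeping each vertex independently with probability $2^{-g}$. Let $n_i=n2^{-gi}$, and let $w=O(\sqrt L/\beta)$ be the first index with $n_w<2Q$. Whp, $n_i/2\le|S_i|\le2n_i$ for all $i\le w$.

The protocol starts by informing $S_w$. Lemma~\ref{lem:long}(a) with $Y=4Q+1$ leaves only exceptional clusters, and we reach their homes by shortest paths from $s$. This takes $O(\lambda\sqrt L\,T)$ rounds. For each $i<w$, we now build plans that inform most of $S_i$ from $S_{i+1}$.

\paragraph{Witnesses.}
Consider the history tree of a broadcast protocol with $T$ rounds. Call its maximal subtrees with at most $2^{gi}Q/4$ leaves \emph{blocks}. Different blocks involve disjoint sets of vertices of $G$. There are at most $8(T+1)n_i/Q$ blocks, and whp each contains at most $Q$ leaves belonging to $S_i$.

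The \emph{stem} of a vertex $t$ consists of the root of its block and the later nodes on the path to its leaf that have more than $2^{gi}$ leaves below them. Let $\ell_i(t)$ be the number of nodes of the stem. Since $q\le2g$,
\begin{equation}\label{eq:stems}
\sum_{i<w}\ell_i(t)\le w+2(T+1)\qquad\text{for every }t.
\end{equation}
Take the vertices $t\in S_i$ with $\ell_i(t)\le\ell$. Their stems project to cores, and the rest of their paths project to legs. Whp each subtree with at most $2^{gi}$ leaves contains $O(\log n)$ leaves from $S_i$, so each vertex lies on $O(T\log n)$ legs. This is an $\ell$-witness.

\paragraph{Plans.}
Apply Lemma~\ref{lem:window} to $S_i$ for the $O(\lambda)$ values $\ell=2^j\lceil T/\sqrt L\rceil$, up to the first one above $T$. Keep each vertex $t$ only in the plan with the smallest $\ell$ that covers it, and call this value $\hat\ell_i(t)$. For each $\ell$, all but $|\{t\in S_i:\ell_i(t)>\ell\}|+2n_i/L^2$ vertices are covered by a plan with parameter at most $\ell$. Hence at most $2n_i/L^2$ vertices are uncovered, and
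\[
\sum_t\hat\ell_i(t)=O\Bigl(\sum_{t\in S_i}\ell_i(t)+n_iT/\sqrt L\Bigr).
\]
By~\eqref{eq:stems} and Markov's inequality, with probability at least $1/3$ we have
\begin{equation}\label{eq:average}
\sum_{i<w}\frac1{n_i}\sum_t\hat\ell_i(t)=O(T).
\end{equation}

Remove from each plan the paths that lie on more than $Q$ routes. There are $\lesssim n_i/Q$ such paths, and each carries $\lesssim1$ members and starting points of other paths. Making these into new homes leaves $\lesssim n_i/Q$ clusters. Next drop the clusters with fewer than $L^42^g$ members. For large $C$, this loses at most $n_i/L^2$ vertices. The plans for $S_i$ are independent of the choice of $S_{i+1}$ within $S_i$. So whp every remaining cluster $D$ has at least $(1-1/L)2^{-g}|D|$ members in $S_{i+1}$.

Finally, delete a member of a plan for $S_i$ if its route meets a plan for some $S_j$ with $j\ge i+3$. Those plans contain $\lesssim n_{i+3}$ vertices, and each vertex lies on $\lesssim Q$ routes of the plans for $S_i$. So at most $n_{i+1}/L^2$ members are deleted. Plans whose indices are distinct but congruent modulo $3$ are now vertex-disjoint.

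\paragraph{The protocol.}
Share the rounds cyclically among the $O(\lambda)$ pairs $(i\bmod3,\ell)$. Each plan runs in consecutive time slots of length proportional to its cost. In each slot, it rehomes and informs the clusters that already have an informed member. So a cluster with parameter $\ell$ is informed within
\[
\Delta(\ell)=O(\lambda^3\beta T+\lambda^4\sqrt L\,\ell)
\]
rounds after any of its undeleted members.

Let $\Theta=C'\lambda^4\sqrt L\,T$ for a large constant $C'$. For a vertex $t$, let $\psi(t)$ be the time from the completion of $S_w$ until $t$ is informed, divided by $\Theta$ and capped at $1$. Put $\Psi_i=\psi(S_i)/n_i$, so $\Psi_w=0$. Bound $\psi$ on each cluster by $\Delta(\ell)/\Theta$ plus its average over the members in $S_{i+1}$, counting deleted members as $1$. This gives
\[
\Psi_i\le(1+2/L)\Psi_{i+1}+O(1/L^2)+\frac1{n_i\Theta}\sum_t\Delta(\hat\ell_i(t)).
\]
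By~\eqref{eq:average} and $w=O(\sqrt L/\beta)$, we get $\Psi_0\le1/4$ when $C'$ is large. So at least $3n/4$ vertices are informed within $O(\Theta)$ rounds. We repeat the algorithm $O(\log n)$ times for each $T$ and return the shortest protocol that informs $3n/4$ vertices. \qed

\section{Combining Partial Protocols}

In the \emph{$D$-port model}, a vertex may make $D$ calls per round.

\begin{lemma}\label{lem:flow}
Suppose that each target vertex has a distribution on paths of at most $h$ edges from informed vertices to it, and that every vertex lies on at most $c$ of the paths in expectation. Then all targets can be informed in $\lceil c/D\rceil+h$ rounds with $D$ ports.
\end{lemma}

\begin{proof}
Delay each path by a uniformly random number of rounds below $\lceil c/D\rceil$. This gives a fractional flow in the time-expanded graph that delivers one unit to each target and sends at most $D$ units out of any vertex in any round. Take an integral flow with the same properties.
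\end{proof}

\begin{lemma}\label{lem:ports}
Suppose we are given $f\ge2$ protocols with $D$ ports and at most $H$ rounds, such that every vertex is informed by at least $f/4$ of them. Then a $D$-port broadcast protocol with $O(H\log^6(fH))$ rounds can be found in randomized polynomial time.
\end{lemma}

\begin{proof}
Put $\kappa=\log(fH)$, $m=\lceil\log_{16}f\rceil$, and $\sigma_r=(1+1/m)^{-r}$, so $\sigma_r>1/3$ for $r\le m$. The \emph{scales} are the $S=O(\kappa)$ numbers $h=2^j/3\le H$ with $j\ge0$. Let $A=96S+1$.

A \emph{timed tree} of spacing $\sigma$ is a rooted subtree of the graph with a time in $[0,H]$ on each vertex. Each child is at least $\sigma$ later than its parent, and at most $D$ children of a vertex have times in any half-open interval of length $\sigma$. We construct families $\mathcal F_0,\dots,\mathcal F_m$ of weighted timed trees. The trees of $\mathcal F_r$ have spacing $\sigma_r$ and weights in $[\min\{1,16^r/f\},1]$, and every vertex lies in trees of total weight at most $A$.

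The \emph{due time} $d_r(v)$ is the least $d$ such that the trees in which $v$ has time at most $d$ weigh at least $1$. The given protocols, with weight $\min\{1,4/f\}$, form $\mathcal F_0$, and $d_0\le H$. We now build $\mathcal F_{r+1}$ with $d_{r+1}\le d_r$. Write $\sigma=\sigma_r$ and $d=d_r$.

\smallskip\noindent\emph{Cutting.}
In each tree, delete the edges from $u$ to its children whenever $u$ is the root or has time at least $d(u)$. The components without the root are \emph{pieces}. A piece has the weight of its tree, a top vertex, and an \emph{anchor}, which is the parent of the top. Its \emph{start} is the time of its top minus $\sigma$. The time of the anchor is at most the start. The pieces in which a vertex has a child weigh less than $1$ in total.

If $v$ is the root of a tree in which its time is at most $d(v)$, put into $\mathcal F_{r+1}$ one single-vertex tree with that time and weight $1$. Otherwise $v$ is a \emph{client}. Choose trees of total weight in $[1,2]$ in which $v$ has time at most $d(v)$. Their pieces containing $v$ \emph{serve} $v$. A piece with start $a$ serves $v$ at scale $h$ if $h\le d(v)-a<2h$.

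The \emph{twig} of a piece at scale $h$ is the union of the paths from its top to the clients it serves at that scale. It inherits the anchor, start, and weight. At each scale, every vertex lies in twigs of total weight at most $3$. The times in a twig are within $2h$ of its start. So its vertices are within $6h$ edges of the anchor, and there are at most $(D+1)^{6h}$ of them.

\smallskip\noindent\emph{Leaders.}
Let $\omega=h/(4m)$. The \emph{group} $(h,j)$ consists of the twigs of scale $h$ with start in $((j-1)\omega,j\omega]$. The twigs serving one client lie in at most $\Gamma=6mS$ groups. In each group, scan the clients whose serving twigs in that group weigh at least $1/(2\Gamma)$. If unclaimed twigs make up at least half of that weight, the client becomes a \emph{leader} and claims them. Each leader claims weight at least $1/(4\Gamma)$, and each client is served by claimed twigs of total weight at least $1/4$.

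\smallskip\noindent\emph{Sampling.}
Fix a scale $h$, and let $M=\lceil64S\ln(e(6f(D+1)^{6h}+1))\rceil=O(\kappa^2hD)$. Keep each claimed twig of weight $y$ independently with probability $\min\{1,My\}$, and give it weight $\max\{y,1/M\}$. We want two properties.
\begin{itemize}
\item A client whose claimed serving twigs at this scale weigh at least $1/(8S)$ retains half of that weight.
\item Every vertex lies in kept twigs of total weight at most $6$.
\end{itemize}
By Chernoff's bound, each requirement fails with probability at most $e^{-M/(64S)}$. Each depends on at most $3f$ twigs, hence on at most $6f(D+1)^{6h}$ other requirements. The algorithmic local lemma~\cite{MT} applies when $ep(\Delta+1)\le1$ for failure probability $p$ and dependency degree $\Delta$. So it finds a choice that meets all requirements.

Over all scales, every client retains weight at least $1/16$. Multiply the weights by $16$ and cap them at $1$. Every vertex now lies in trees of total weight at most $A$, including its single-vertex tree.

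\smallskip\noindent\emph{Retiming.}
In a kept twig with start $a$ and scale $h$, replace each time $t$ by
\[
\max\Bigl\{t,\ a+h-\frac{a+h-t}{1+1/m}\Bigr\},
\]
and put the twig into $\mathcal F_{r+1}$, rooted at its top. Its spacing is $\sigma_{r+1}$. A client $v$ that it serves still has time at most $d(v)$, because $a+h\le d(v)$. Thus $d_{r+1}\le d_r$. The new time of the top is at least $a+2\omega$, which exceeds $(j+1)\omega$ in group $(h,j)$.

\smallskip\noindent\emph{Activation.}
Suppose the anchors of group $(h,j)$ are informed. We inform the tops of its kept twigs in two steps. First, each leader uses the paths from the anchors through its claimed twigs, with probabilities proportional to the weights. A vertex lies on at most $12\Gamma$ of these paths in expectation as a twig vertex. It is the anchor of twigs of this group of total weight at most $4ADh$, which adds at most $16\Gamma ADh$. By Lemma~\ref{lem:flow}, the leaders are informed in $O(\kappa^3h)$ rounds. Second, the message goes up each kept twig from its leader to its top. A vertex lies in at most $6M$ kept twigs, so this takes $O(\kappa^2h)$ rounds.

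\smallskip\noindent\emph{The protocol.}
Give each pair $(r,h)$ its own channel with $O(\kappa^4)$ rounds per unit of time, and activate group $(h,j)$ during $[j\omega,(j+1)\omega]$. One more channel executes the trees of $\mathcal F_m$. They have weight $1$, so each vertex lies in at most $A$ of them. Divide time into slots of length $1/6$, and make each call in the last slot that ends by the time of the child. This needs at most $A$ rounds per slot. Interleaving the channels uses $O(\kappa^6H)$ rounds.

We show by induction on time that the root of every tree in every family is informed by its time, and that every vertex $v$ is informed by $d_m(v)$. The roots of $\mathcal F_0$ are $s$. A single-vertex tree repeats a root of the previous family. The top of a twig in group $(h,j)$ is informed by time $(j+1)\omega$, provided the anchors are informed by time $j\omega$. Each anchor $u$ is a root with time at most $j\omega$, or satisfies $d_m(u)\le d_r(u)\le j\omega$, so induction applies. Finally, $v$ lies in a tree of $\mathcal F_m$ with time at most $d_m(v)$, and the root of that tree is informed on time. Since $d_m\le H$, all vertices are informed.
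\end{proof}

\subsection*{Proof of Theorem~\ref{thm:combine}}

We may assume $f\ge2$. If $H\le L^5$, apply Lemma~\ref{lem:ports} with $D=1$. Otherwise put $d=\lceil\sqrt{H/L}\rceil\ge2f$ and $D=d(d+1)$. We compress each protocol to $O(L)$ rounds with $D$ ports.

In its history tree, call the edge from each internal node to a child with the most leaves \emph{heavy}. A root-to-leaf path has at most $L$ other edges. Cut the maximal heavy paths into \emph{blocks} just before the times divisible by $d^2$. Cut the blocks into \emph{segments} just before the times divisible by $d$. Represent each block and segment by the vertex of its first node. A block calls its at most $d$ segments. A segment calls the at most $d+1$ blocks and leaves attached to it.

A root-to-leaf path meets at most $2L+1$ blocks, so these calls take $O(L)$ rounds. The nodes of one vertex lie on a single downward path. In any round, the vertex therefore acts for one block or for at most $d$ segments of one block, and makes at most $D$ calls. Each call corresponds to a path of $G$ with at most $d^2$ edges. A vertex is internal to such a path only if the path contains the edge of the history tree that informs it. This holds for at most $2d$ of the paths.

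Apply Lemma~\ref{lem:ports} in the auxiliary graph whose edges are these calls, taken over all $f$ protocols. We obtain $O(\lambda^6L)$ rounds with $D$ ports. Every vertex of $G$ is internal to at most $2df\le D$ of the underlying paths. After dropping duplicate calls to a vertex, Lemma~\ref{lem:route} simulates each round in $O(D)$ telephone rounds. The total is $O(\lambda^6LD)=O(\lambda^6H)$. \qed

\subsection*{Proof of Theorem~\ref{thm:main}}

Let $f=\lceil3L\rceil$, and give every vertex weight $2^f$. Repeat the following $f$ times. Attach to each vertex $v$ a binomial tree rooted at $v$ whose number of vertices equals the weight of $v$. The new graph has polynomial size and broadcast time at most $b(G,s)+f=O(b(G,s))$. Apply Theorem~\ref{thm:most} to it and restrict the protocol to $G$. The informed vertices of $G$ carry at least $3/4$ of the weight. Halve their weights.

Each repetition multiplies the total weight by at most $5/8$. A vertex informed by $c$ of the protocols thus satisfies $2^{-c}\le n(5/8)^f$, so $c\ge f/4$. Every protocol has $O(\lambda^4\sqrt L)\cdot b(G,s)$ rounds, and Theorem~\ref{thm:combine} completes the proof. \qed

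\section{Conclusion}

We have shown that the broadcast time of an undirected graph can be approximated within $(\log n)^{1/2+o(1)}$ in randomized polynomial time.

The square root balances the number of windows against the number of short merging steps inside a window. Those steps themselves solve a smaller multicast problem. Can the method be applied recursively to obtain the ratio $(\log n)^\varepsilon$ in polynomial time for every fixed $\varepsilon>0$?

Lemma~\ref{lem:long} uses the fact that an optimal protocol reaches every vertex, so our proof does not cover multicast. Does the same ratio hold there? Finally, can the algorithm be derandomized?

\end{document}
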